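\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Kt}{\mathrm{K}}
\newcommand{\St}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\BPn}{\mathrm{BP}\langle n\rangle}
\newcommand{\om}[1]{[\omega^{(#1)}_{p^\infty}]}
\DeclareMathOperator{\End}{End}
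\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{The Telescope Conjecture Fails After Cyclotomic Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, at every prime and every height $h\ge 3$, the infinite cyclotomic extension of the $T(h)$-local sphere is not $K(h)$-local.
Thus cyclotomic completion differs from $K(h)$-localization, which answers a question of Barthel--Carmeli--Schlank--Yanovski at these heights.
We use the higher semiadditivity of chromatically localized algebraic K-theory to move the question down to height $n=h-1$.
There we show that the $T(n+1)$-localized K-theory of $E_n^{hH}$ fails to be $K(n+1)$-local for every infinite closed subgroup $H$ of the Morava stabilizer group, and in particular for the kernel of the determinant.
\end{abstract}

\tableofcontents

\section{Introduction}

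\subsection{Overview}

\subsubsection{Higher Roots of Unity}

The category $\Sp_{T(h)}$ is $\infty$-semiadditive \cite{TeleAmbi}.
Carmeli--Schlank--Yanovski \cite{Cyclo} used this to adjoin roots of unity of height $h$ to its unit, obtaining the \emph{infinite cyclotomic extension} $\Sph_{T(h)}\om{h}$.
It lifts the extension of $\Sph_{K(h)}$ classified by the determinant character $\det\colon\GG_h\to\ZZ_p^\times$ of the extended Morava stabilizer group.
Bousfield localization of $\Sp_{T(h)}$ at this ring is called \emph{cyclotomic completion}, and it gives inclusions
\[
\Sp_{K(h)}\subseteq(\Sp_{T(h)})^\wedge_{\mathrm{cyc}}\subseteq\Sp_{T(h)}.
\]
Barthel--Carmeli--Schlank--Yanovski \cite[Question 7.36]{Fourier} asked where the middle category sits between the outer two.
The first inclusion is an equality exactly when $\Sph_{T(h)}\om{h}$ is $K(h)$-local, a possibility already raised in \cite{Cyclo}.

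Burklund--Hahn--Levy--Schlank \cite{BHLS} disproved the telescope conjecture by showing that the second inclusion is strict for $h\ge2$; see \cite{Survey} for a recent exposition.
Their theorem does not decide whether the first inclusion is strict, that is, whether the roots of unity account for the whole failure of the conjecture.
We show that from height $3$ on they do not.

\begin{theorem}[Theorem \ref{main}]\label{thmA}
Let $p$ be any prime and let $h\ge3$.
Then $\Sph_{T(h)}\om{h}$ is not $K(h)$-local, and so
\[
\Sp_{K(h)}\subsetneq(\Sp_{T(h)})^\wedge_{\mathrm{cyc}}.
\]
\end{theorem}

\subsubsection{Semiadditivity and Redshift}

Our starting point is the idea of Ben-Moshe--Schlank \cite{BMS} that algebraic K-theory should be treated as a higher semiadditive functor.
Constructions made from $\pi$-finite spaces at height $n$, such as roots of unity, then control the corresponding constructions at height $n+1$.
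Ben-Moshe--Carmeli--Schlank--Yanovski \cite{BMCSY}, extending \cite{CMNN}, proved that the functor $\KK=L_{T(n+1)}\Kt$ is indeed higher semiadditive at height $n$.
They deduced that it preserves Galois extensions for finite $p$-groups, and that
\[
\KK(\Sph_{K(n)}\om{n})\simeq\KK(\Sph_{K(n)})\om{n+1}.
\]
The right hand side is a module over the ring in Theorem \ref{thmA}, for $h=n+1$.
The left hand side is the K-theory of the fixed points of the Lubin--Tate spectrum $E_n$ for the group $\ker(\det)$, which has dimension $n^2-1$.
Theorem \ref{thmA} is therefore a consequence of the following.

\begin{theorem}[Theorem \ref{subgroups}]\label{thmB}
Let $n\ge1$ and let $H\le\GG_n$ be an infinite closed subgroup.
Then $L_{T(n+1)}\Kt(E_n^{hH})$ is not $K(n+1)$-local.
\end{theorem}

For $n=1$ the group $\ker(\det)$ is trivial, so this method says nothing about the case $h=2$ of the question.

In the examples of \cite{BHLS}, cyclotomic completion restores descent for an action of $\ZZ$.
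For elements of determinant one, we show that it does not.

\begin{theorem}[Theorem \ref{coassembly}]\label{thmC}
Let $\ZZ$ act on $E_n$ through a strict automorphism $g\in\GG_n$ of infinite order.
Then the coassembly map
\[
L_{T(n+1)}\Kt(E_n^{h\ZZ})\to(L_{T(n+1)}\Kt(E_n))^{h\ZZ}
\]
is not an equivalence.
If $\det(g)=1$, then its source and target are both cyclotomically complete.
\end{theorem}

\subsubsection{Two Bounds on an Euler Class}

Fix $g$ as in Theorem \ref{thmC}.
The rings $E_n^{hp^i\ZZ}$ form a tower of cyclic Galois extensions at height $n$, and by semiadditivity their K-theories form such a tower at height $n+1$.
Each finite stretch of this tower has an Euler class, and we estimate its order of nilpotence in two ways.

After $K(n+1)$-localization, the order is bounded independently of the stretch.
For this we construct an algebra over $E_{n+1}$ with a circle action whose $C_p$-Tate construction splits the tower at height $n$.
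Before $K(n+1)$-localization, the order is unbounded.
For this we map K-theory to the topological Hochschild homology of $\tau_{\ge0}E_n$, twisted by a power of $g$.
A given power of the Euler class is non-zero there when the twist is close to the identity, and the Frobenius shows that it is then $v_{n+1}$-periodic.

\subsubsection{Relationship to Earlier Work}

The plan of comparing $T(n+1)$-local and $K(n+1)$-local descent for a $\ZZ$-action is due to \cite{BHLS}.
So is the use of twisted $\THH$, and of a B\"okstedt class which is a transfer.
For $n=1$, Theorems \ref{thmB} and \ref{thmC} are essentially their results.
Their asymptotic constancy theorem applies to locally unipotent actions on rings of finite fp-type, and they apply it to Adams operations on $\BPn$.
An Adams operation of infinite order has determinant of infinite order, so these examples do not contain the roots of unity.
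To use other elements of $\GG_n$ we work with $\tau_{\ge0}E_n$, which is not of finite fp-type for $n\ge2$.
In place of asymptotic constancy we prove two estimates which hold for all powers of $g$ at once (Propositions \ref{segal} and \ref{canvan}).
They are twisted forms of the Segal conjecture and of canonical vanishing, the two properties through which Hahn--Wilson \cite{HW} proved redshift for $\BPn$.

The $K(n+1)$-local bound builds on Yuan's use \cite{Yuan} of the Tate construction of $E_{n+1}$ to study K-theory at height $n$, and on the Lubin--Tate theories of perfect rings \cite{Ell2,Null}.
The relation between descent along a profinite tower and uniform nilpotence comes from Clausen--Mathew \cite{CM}.

\subsection{Organization}

In Section \ref{sec-k}, we recall the results on K-theory that we need, and attach a Galois tower and its Euler classes to $g$.

In Section \ref{sec-thh}, we study twisted $\THH$ and prove the two uniform estimates.

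In Section \ref{sec-bounds}, we prove the lower and upper bounds on the nilpotence of the tower.

In Section \ref{sec-main}, we compare the bounds and deduce the three theorems.

\subsection{Conventions}

We fix a prime $p$ and a height $n\ge1$.
Categories are $\infty$-categories.

\begin{enumerate}
\item A \emph{ring} is an $\mathbb{E}_\infty$-ring spectrum.
A \emph{$G$-ring} is a ring with a Borel action of $G$.
A spectrum is \emph{$b$-truncated} if its homotopy groups vanish in degrees $>b$.
Finite spectra are $p$-local.

\item We write $E=E_n$ for the Lubin--Tate spectrum of the Honda formal group over $\kappa=\mathbb{F}_{p^n}$, and $e=\tau_{\ge0}E$.
Thus $\pi_*e=W(\kappa)[[u_1,\dots,u_{n-1}]][u]$ with $|u|=2$.
We let $\mm=(p,u_1,\dots,u_{n-1})\subset\pi_0e$.

\item We write $\KK=L_{T(n+1)}\Kt$.

\item We fix a finite spectrum $F_0$ of type $n+1$ with a $v_{n+1}$-self map $v$ \cite{HS}, and regard $v$ as an element of $\pi_{|v|}F$, where $F=\End(F_0)$.
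For every spectrum $Y$ we have $(L_{T(n+1)}Y)\otimes F\simeq Y\otimes F[v^{-1}]$.

\item We regard $C_{p^j}=\ZZ/p^j$ both as a quotient of $\ZZ$ and as a subgroup of the circle $\TT$.
We write $\lambda$ for the standard character of $\TT$ and for its restrictions.
For a character $\chi$ of $G$, the \emph{Euler class} $a_\chi\colon S^0\to S^\chi$ is the inclusion of the poles.

\item For a $G$-ring $Y$, the unit of $Y$ gives a class
\[
v^Ma_\chi^N\in\pi_{M|v|}(Y\otimes F\otimes S^{N\chi})^{hG}.
\]
If it is zero, we say that $v^Ma_\chi^N$ \emph{vanishes on $Y$}.
These classes are preserved by unital equivariant maps.
\end{enumerate}

\section{Chromatically Localized K-Theory}\label{sec-k}

In this section we collect the input from algebraic K-theory and introduce the tower that is studied in the rest of the paper.
The outcome is Proposition \ref{split-euler}, which turns a descent property of the tower into the vanishing of Euler classes.

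\subsection{Purity and Semiadditivity}

\begin{thm}\label{purity}
Let $S$ be a ring and let $m\ge2$.
\begin{enumerate}
\item \textup{(\cite[Purity Theorem]{LMMT}, \cite{CMNN})} The map $S\to L_{T(m-1)\oplus T(m)}S$ induces an equivalence on $L_{T(m)}\Kt$.
\item \textup{(Dundas--Goodwillie--McCarthy and Mitchell, see \cite[\S1.2]{BHLS})} If $S$ is connective, then the trace $\Kt(S)\to\TC(S)$ is a $T(m)$-equivalence.
\item \textup{(\cite{Yuan})} $\KK(E)\ne0$.
\end{enumerate}
\end{thm}

Recall that for a finite group acting on a $T(m)$-local spectrum, the norm map is a $T(m)$-equivalence \cite{Kuhn}.
We use the compatibility of $\KK$ with higher semiadditivity in the following three forms.

\begin{thm}\label{semiadd}
Let $G$ be a finite $p$-group.
\begin{enumerate}
\item \textup{(\cite[Theorem B]{CMNN})} Let $S$ be a ring with $L_{T(n)}S^{tC_p}=0$, and let $G$ act $S$-linearly on an $S$-linear idempotent complete stable category $\CC$. Then $\KK(\CC^{hG})\simeq\KK(\CC)^{hG}$.
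\item \textup{(\cite[Corollary 1.4]{BMCSY})} The functor $\KK$ takes $T(n)$-local $G$-Galois extensions to $T(n+1)$-local $G$-Galois extensions.
\item \textup{(\cite[Theorem B]{BMCSY})} For a $T(n)$-local ring $S$, we have $\KK(S\om{n})\simeq\KK(S)\om{n+1}$.
\end{enumerate}
\end{thm}

For $m\ge1$, a bounded above spectrum is $T(m)$-acyclic.
So is its Tate construction for any finite group action, since the orbits are acyclic and the fixed points are bounded above.
We use this without further mention.

Finally, $\THH$ is left adjoint to the forgetful functor from $\TT$-rings to rings \cite[Proposition IV.2.2]{NS}.
For a $\TT$-ring $Z$, the trace and the counit thus give a natural map of rings
\begin{equation}\label{trace}
\Kt(Z)\to\THH(Z)^{h\TT}\to Z^{h\TT}.
\end{equation}

\subsection{The Tower of an Automorphism}

Until the end of Section \ref{sec-bounds}, we fix a strict automorphism $g\in\GG_n$ of infinite order, and let $\ZZ$ act on $E$ and $e$ through it.
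The element $g$ acts trivially on $\kappa$, and for $r\ge1$ the closure $\Gamma_r$ of $\langle g^r\rangle$ is isomorphic to $\ZZ_p$.

\begin{defn}
For $r\ge1$ we set
\[
A_r=E^{hr\ZZ},\qquad R_r=e^{hr\ZZ},\qquad B_r=\KK(A_r),
\]
and we drop the subscript when $r=1$.
The rings with subscript $rp^k$ carry an action of $r\ZZ/rp^k\ZZ=C_{p^k}$.
\end{defn}

The map $R_r\to A_r$ has bounded above fiber, and both rings are $T(m)$-acyclic for $m>n$.
By Theorem \ref{purity}(1), we have $\KK(R_r)\simeq B_r$, and $\Kt(R)$ is $T(m)$-acyclic for $m\ge n+2$.

\begin{lem}\label{galois}
\leavevmode
\begin{enumerate}
\item If $r'$ is prime to $p$, then $A_{p^i}\to A_{p^ir'}$ is an equivalence.
\item The map $A\to A_{p^i}$ is a $T(n)$-local $C_{p^i}$-Galois extension.
\item If a $K(n)$-local $A$-algebra $S$ receives a ring map from $E$, then it receives an $A$-algebra map from $A_{p^i}$, for every $i$.
\end{enumerate}
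\end{lem}

\begin{proof}
All tensor products in this proof are $K(n)$-localized.
By \cite{DH}, $\pi_*(E\otimes E)$ is the ring of continuous functions $C(\GG_n,E_*)$, and the action on the second factor is by right translation.
The map $\GG_n\to\GG_n/\Gamma_r$ has a continuous section.
The difference operator on continuous functions on $\ZZ_p$ is surjective, with kernel the constants.
Therefore
\[
\pi_*(E\otimes A_r)=C(\GG_n/\Gamma_r,E_*).
\]
Since $E\otimes-$ is conservative, this proves (1).

The finite covering $\GG_n/\Gamma_{p^i}\to\GG_n/\Gamma_1$ is trivial.
The corresponding idempotents decompose $E\otimes A_{p^i}$ into $p^i$ copies of $E\otimes A$, which are freely permuted by $C_{p^i}$.
Projecting to one of them proves (3).
It also follows that $A_{p^i}\otimes_AA_{p^i}\to\prod_{C_{p^i}}A_{p^i}$ is an equivalence.
As $A\simeq A_{p^i}^{hC_{p^i}}$, and as $T(n)$- and $K(n)$-localization agree on $A$-modules, we get (2).
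\end{proof}

\begin{defn}
A $T(n+1)$-local $B$-module is \emph{split} if, for every $i$, it is the restriction of a $B_{p^i}$-module.
It is \emph{nilpotent} if it lies in the thick subcategory generated by the split modules.
\end{defn}

\begin{prop}\label{split-euler}
Suppose that the $B$-module $B\otimes F$ is nilpotent.
Then there is an $N$ with the following property: for all $r,k\ge1$ there is an $M$ such that $v^Ma_\lambda^N$ vanishes on the $C_{p^k}$-ring $\Kt(R_{rp^k})$.
\end{prop}

\begin{proof}
Choose $N$ such that $B\otimes F$ is a retract of a module with a filtration of length $N$ whose layers are split.
Write $r=p^ir'$ with $r'$ prime to $p$, and put $G=C_{p^k}$.
By Lemma \ref{galois}(1), the $G$-ring $B_{rp^k}$ is the restriction of $B_{p^{i+k}}$ along an embedding $G\le C_{p^{i+k}}$.
By Lemma \ref{galois}(2) and Theorem \ref{semiadd}(2), the map $B\to B_{p^{i+k}}$ is a Galois extension.
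For a split module $P$, the $T(n+1)$-localized tensor product is therefore
\[
B_{rp^k}\otimes_BP\simeq\prod_{C_{p^{i+k}}}P.
\]
This $G$-spectrum is coinduced from the trivial group, so $a_\lambda$ acts on it by zero.
It follows that $a_\lambda^N$ acts by zero on $B_{rp^k}\otimes F\simeq Y\otimes F[v^{-1}]$, where $Y=\Kt(R_{rp^k})$.

It remains to see that the map
\begin{equation}\label{uninvert}
(Y\otimes S^{N\lambda})^{hG}\otimes F[v^{-1}]\to(Y\otimes F[v^{-1}]\otimes S^{N\lambda})^{hG}
\end{equation}
is an equivalence.
Let $\CC$ be the category of perfect $R_{rp^k}$-modules.
The norm map factors as $Y_{hG}\to\Kt(\CC^{hG})\to Y^{hG}$, where the second map is unital \cite[\S2]{CMNN}.
The spectrum $E^{tC_p}$ is $T(n)$-acyclic, hence so are $e^{tC_p}$ and $R^{tC_p}$.
By Theorem \ref{semiadd}(1) and the invertibility of the $T(n+1)$-local norm, $Y_{hG}\to\Kt(\CC^{hG})$ is a $T(n+1)$-equivalence.
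Thus the unit of $L_{T(n+1)}Y^{tG}$ is zero, and the $Y^{tG}$-module $(Y\otimes S^{N\lambda})^{tG}$ is $T(n+1)$-acyclic.
The norm therefore identifies both sides of \eqref{uninvert} with $(Y\otimes S^{N\lambda})_{hG}\otimes F[v^{-1}]$.
\end{proof}

\section{Twisted Topological Hochschild Homology}\label{sec-thh}

In this section we construct the rings in which we shall detect Euler classes.
We then prove the Segal conjecture and canonical vanishing for them, with bounds which do not depend on the twist.

\subsection{Definition and Properties}

For an $S$-bimodule $M$, the spectrum $\THH(S;M^{\otimes_Sp^j})$ carries an action of $C_{p^j}$ by rotation.
The Tate diagonal induces a natural Frobenius map
\begin{equation}\label{frob}
\THH(S;M)\to\THH(S;M^{\otimes_Sp})^{tC_p},
\end{equation}
which is $C_{p^j}$-equivariant when applied to $M^{\otimes_Sp^j}$ \cite[Theorem D and Example 1.2]{KMN}.

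\begin{defn}
Let $\gamma$ be an automorphism of a ring $S$.
For an $S$-module $P$, let $P_\gamma$ be the bimodule obtained by restriction along $(1,\gamma)\colon S\otimes S\to S$.
We define
\[
X_j(S,\gamma)=\THH(S;S_\gamma^{\otimes_Sp^j}),
\]
and we write $\varphi\colon X_j(S,\gamma)\to X_{j+1}(S,\gamma)^{tC_p}$ for the Frobenius.
\end{defn}

The map $\varphi$ is unital, by naturality with respect to $\Sph\to S$.
The underlying spectrum of $X_j(S,\gamma)$ is $X_0(S,\gamma^{p^j})$, and $X_j(S,1)$ is $\THH(S)$ with the restricted circle action.

Relative tensor products of rings are pushouts.
Hence the cyclic bar construction which defines $X_j(S,\gamma)$ is a colimit in rings, indexed by a circle divided into $p^j$ arcs.
In other words, if we view $(S,\gamma)$ as a $\ZZ$-ring, then $X_j(S,\gamma)$ is the $C_{p^j}$-ring obtained by left Kan extension along $q_j\colon B\ZZ\to BC_{p^j}$.

\begin{lem}\label{k-to-x}
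For $j\ge k$, there is a map of $C_{p^k}$-rings $\Kt(S^{hp^k\ZZ})\to X_j(S,\gamma)^{hC_{p^{j-k}}}$.
\end{lem}

\begin{proof}
Write $X=X_j(S,\gamma)$.
As $B\ZZ\simeq\TT_{hC_{p^j}}$, we have $q_{j*}q_j^*X\simeq\map(\TT_+,X)$ with the diagonal $C_{p^j}$-action.
Translation gives a commuting $\TT$-action with fixed points $X$.
Hence
\[
Z=q_{k*}q_j^*X\simeq\map(\TT_+,X)^{hC_{p^{j-k}}}
\]
is a $(C_{p^k}\times\TT)$-ring with $Z^{h\TT}\simeq X^{hC_{p^{j-k}}}$.
The unit $S\to q_j^*X$ induces a map of $C_{p^k}$-rings $S^{hp^k\ZZ}=q_{k*}S\to Z$.
Apply $\Kt$ and compose with \eqref{trace}.
\end{proof}

We now specialize to $S=e$.
Put $\Lambda=e/(p,u)=\kappa[[u_1,\dots,u_{n-1}]]$.

\begin{lem}\label{fg}
For every automorphism $\gamma$ of $e$, each homotopy group of $X_0(e,\gamma)/p$ is finitely generated over $\pi_0e$.
In particular, $X_0(e,\gamma)/p$ is $\mm$-complete.
\end{lem}

\begin{proof}
The ring $\Lambda$ is noetherian and F-finite, so its absolute cotangent complex $L_\Lambda$ is almost perfect \cite[Proposition 3.3.7]{Ell2}.
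So is $L_{\Lambda/e}$, since $e$ is noetherian, and therefore so is $\Lambda\otimes_eL_e$.

Let $X=X_0(e,\gamma)$.
The map $e\to X$ is a base change of the multiplication $e\otimes e\to e$, so $L_{X/e}\simeq\Sigma X\otimes_eL_e$.
Thus $\Lambda\otimes_eX$ is a connective $\Lambda$-algebra with almost perfect cotangent complex, and its $\pi_0$ is a quotient of $\Lambda$.
By \cite[Theorem 7.4.3.18 and Proposition 7.2.4.31]{HA}, its homotopy groups are finitely generated over $\Lambda$.
Since $\Lambda\otimes_eX=X/(p,u)$ and $|u|>0$, the claim follows by induction on the degree.
\end{proof}

\begin{lem}\label{nakayama}
Let $V$ be a finite spectrum of type $>n$.
There is a constant $c$ such that, for every $e$-module $P$ for which $P/p$ is $\mm$-complete and $\kappa\otimes_eP$ is $b$-truncated, the spectrum $V\otimes P$ is $(b+c)$-truncated.
\end{lem}

\begin{proof}
Let $x\in\pi_0e$, and let $Q$ be an $x$-complete module such that $Q/x$ is $b$-truncated.
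For $i>b$, the element $x$ acts surjectively on the derived $x$-complete group $\pi_iQ$, which is therefore zero.
Applying this to each $u_i$ in turn shows that $\Lambda\otimes_eP$ is $b$-truncated.
The perfect $e$-module $V\otimes e$ vanishes after inverting either $p$ or $u$.
It therefore lies in the thick subcategory generated by $e/(p,u)=\Lambda$, and this gives $c$.
\end{proof}

The reduction modulo $(\mm,u)$ does not see the twist, and is controlled by the ring $\kappa\otimes_e\kappa$.
This ring has $\pi_0=\kappa$ and finite total homotopy.
Its Postnikov tower shows that
\begin{equation}\label{koszul}
\text{$\kappa\otimes_e\kappa$ is a finite extension of shifts of $\kappa$, as a module over itself.}
\end{equation}

\subsection{The Segal Conjecture}

\begin{prop}\label{segal}
There is a $b$ such that, for all $r\ge1$ and $j\ge0$, the fiber of
\[
\varphi\otimes F\colon X_j(e,g^r)\otimes F\to X_{j+1}(e,g^r)^{tC_p}\otimes F
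\]
is $b$-truncated.
\end{prop}

\begin{proof}
Let $\Phi_S(M)$ denote the fiber of \eqref{frob}.
It is an exact functor of $M$, because the mixed terms in the $p$-th power of an extension are induced from the trivial group, as in \cite[Proposition III.1.1]{NS}.
We have to bound $F\otimes\Phi_e(e_\gamma)$, where $\gamma=g^{rp^j}$.
By exactness, $\Phi_e(e_\gamma)$ is an $e$-module, and $\Phi_e(P_\gamma)\simeq P\otimes_e\Phi_e(e_\gamma)$ for perfect $P$.
We verify the two hypotheses of Lemma \ref{nakayama}.

First, let $x\in\mm$.
Modulo $p$, the source of \eqref{frob} for $M=e_\gamma$ is $x$-complete by Lemma \ref{fg}.
On the target, $x$ acts through the equivariant endomorphism $x^{\otimes p}$ of $X_1(e,\gamma)$.
Its underlying map is multiplication by an element of $\mm$.
By Lemma \ref{fg}, the tower obtained by iterating it on $X_1(e,\gamma)/p$ has limit zero.
The Tate construction commutes with limits of towers of connective spectra, so the target is also $x$-complete modulo $p$.
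Hence $\Phi_e(e_\gamma)/p$ is $\mm$-complete.

Second, $\kappa\otimes_e\Phi_e(e_\gamma)\simeq\Phi_e(\kappa_\gamma)$.
The bimodule $\kappa_\gamma$ is discrete and $\gamma$ acts trivially on $\kappa$, so this is $\Phi_e(\kappa)$, independently of $\gamma$.
By cyclic invariance \cite[Theorem E]{KMN},
\[
\Phi_e(\kappa)=\Phi_e(\kappa\otimes_\kappa\kappa)\simeq\Phi_\kappa(\kappa\otimes_e\kappa).
\]
Indeed, both Frobenius maps are induced by the Tate diagonal on the cyclic bar construction with two vertices, labelled $e$ and $\kappa$.
By \eqref{koszul}, the right hand side is a finite extension of shifts of $\Phi_\kappa(\kappa)$.
This spectrum is bounded above, by \cite[Corollary IV.4.13]{NS} and \'etale base change from $\Fp$ to $\kappa$.
\end{proof}

\subsection{Canonical Vanishing}

For a ring $S$, consider the $\TT$-equivariant map
\begin{equation}\label{sigma}
S^{\lambda-1}\otimes S\to\TT_+\otimes S\to\THH(S),
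\end{equation}
where the first arrow comes from the cofiber sequence $\TT_+\to S^0\to S^\lambda$.
Its underlying map is the suspension $\sigma\colon\Sigma S\to\THH(S)$.
Recall that $\pi_*\THH(\kappa)=\kappa[\mu]$ with $|\mu|=2$.
We first show that, after tensoring with a finite spectrum, a power of $\mu$ is the suspension of a $g$-invariant class up to a nilpotent error.

\begin{lem}\label{epsilon}
There are a non-zero finite spectrum $U$ of type $>n$ and a class $\epsilon\in\pi_d(R\otimes\End(U))$, for some $d$, such that the image of $\sigma\epsilon$ in $\pi_*(\THH(\kappa)\otimes\End(U))$ becomes invertible after inverting $\mu$.
\end{lem}

\begin{proof}
Write $H_*$ for mod $p$ homology, $\St$ for the Steenrod algebra, and $\St(t)$ for its standard finite subalgebra, which contains the Milnor primitives $Q_0,\dots,Q_t$.
Let $J_t\subset\St_*$ be the dual of $\St\otimes_{\St(t)}\Fp$.
It vanishes in positive degrees less than $p^t$, and it is contained in $H_*\BPn$ if $t\ge n$.
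For every $t$ there is a non-zero finite spectrum with $\St(t)$-free cohomology \cite{Mitchell}.

\emph{Step 1: invariant homology classes.}
The standard unital maps $\BPn\to E(n)\to E$ give a unital map of spectra $\iota\colon\BPn\to e$.
It exhibits $e$ as a retract of $\BPn\otimes e$.
Let $W\neq0$ be a finite spectrum with $\St(n)$-free cohomology.
Then $\BPn\otimes W$ has $\St$-free cohomology, so it is a sum of shifts of $\Fp$, and $W$ has type $>n$.
Hence $e\otimes W$ is a retract of an $\Fp$-module, and the Hurewicz map gives an isomorphism
\begin{equation}\label{prim}
\pi_*(e\otimes W)\cong\{\text{comodule primitives in }H_*(e\otimes W)\}.
\end{equation}
The left hand side is bounded above by Lemma \ref{nakayama}.
Tensoring with a bottom class of $H_*W$, we see that the primitives of $H_*e$ are bounded above as well.
Choose $t\ge n$ such that they lie in degrees less than $p^t$.

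The map $(g-1)\iota_*$ kills $1$, so it takes $J_t$ onto a subcomodule of $H_*e$ concentrated in degrees $\ge p^t$.
A non-zero element of lowest degree in this subcomodule would be primitive.
We conclude that $g$ fixes $\iota_*(J_t)$ pointwise.

\emph{Step 2: the class.}
Put $m=t+1$ and $d=|Q_m|=2p^m-1$.
Choose $U\neq0$ with $\St(m)$-free cohomology, and put $W=\End(U)$.
The module $H_*W=H^{-*}(DW)$ is free over $\St(m)$, hence injective.
In the quotient of $\St(m)\otimes_{\St(t)}\Fp$ by the elements of degree $>d$, the class of $Q_m$ is non-zero and spans a trivial submodule.
By injectivity, the assignment $Q_m\mapsto1\in H_0W$ extends to this quotient.
We obtain a class $x\in H_dW$ which is killed by the augmentation ideal of $\St(t)$ and satisfies $Q_mx=1$.

Viewed as a map $\Sigma^dDW\to\Fp$, the class $x$ induces a map on homology with image in $J_t$.
Composing with $\iota_*$ gives a comodule map $H_*(\Sigma^dDW)\to H_*e$, which is $g$-invariant by Step 1.
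By \eqref{prim}, it corresponds to a $g$-invariant element of $\pi_d(e\otimes W)$.
We let $\epsilon$ be a lift of this element to $R\otimes W$.
As $\iota$ is unital, the image of $\epsilon$ in $\pi_d(\kappa\otimes W)$ is $x$.

\emph{Step 3: its suspension.}
We use B\"okstedt's computation of $H_*\THH(\Fp)=\St_*[\mu]$, for which see \cite[\S5]{AR}.
The operator $\sigma$ is a derivation.
Up to units and modulo the augmentation ideal of $\St_*$, it takes $\bar\tau_s$ to $\mu^{p^s}$ (for $p=2$, read $\bar\xi_{s+1}$ for $\bar\tau_s$).
It follows that the map $\sigma\colon\Sigma\Fp\to\THH(\Fp)\simeq\bigoplus_i\Fp\cdot\mu^i$ is $\sum_sc_s\mu^{p^s}Q_s$, for some $c_s\in\Fp^\times$.
Since $Q_sx=0$ for $s<m$, we get
\[
\sigma x=c_m\mu^{p^m}+\sum_{s>m}c_s\mu^{p^s}Q_sx\quad\in\kappa[\mu]\otimes\End(H_*U).
\]
For $s>m$, the endomorphism $Q_sx$ of $H_*U$ has negative degree.
The last sum is therefore nilpotent.
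\end{proof}

\begin{prop}\label{canvan}
Let $V$ be a finite spectrum of type $\ge n+2$.
There are $b$ and $c$ such that, for all $r\ge1$ and $j\ge0$, the map
\[
a_\lambda^c\colon X_j(e,g^r)\otimes V\to X_j(e,g^r)\otimes V\otimes S^{c\lambda}
\]
factors through a $b$-truncated object of $\Sp^{BC_{p^j}}$.
\end{prop}

\begin{proof}
Consider the Verdier quotient of $\prod_{r,j}\Sp^{BC_{p^j}}$ by the families which are uniformly bounded above.
The conclusion says that $a_\lambda$ acts nilpotently on the family $X_j(e,g^r)\otimes V$ in this quotient.
The finite spectra $V$ which satisfy it therefore form a thick subcategory $\mathcal{T}$.
Throughout the proof, we regard $X=X_j(e,g^r)$ as an equivariant $\THH(R)$-algebra by means of the map of $\ZZ$-rings $(R,1)\to(e,g^r)$.

We first show that $\mathcal{T}$ contains the spectrum $U$ of Lemma \ref{epsilon}.
Applying \eqref{sigma} to $\epsilon$ and extending scalars gives an equivariant $X$-linear map
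\[
\nu\colon S^{\lambda-1+d}\otimes X\otimes U\to X\otimes U.
\]
It factors through an object of the form $\TT_+\otimes(-)$, on which $a_\lambda$ is null.
Hence $a_\lambda\circ\nu$ is null, and $a_\lambda$ factors through the cofiber $P$ of $\nu$.
It suffices to bound $P$ independently of $r$ and $j$.

By Lemma \ref{fg}, the $e$-module $P/p$ is $\mm$-complete.
Since $g$ acts trivially on $\kappa$, the ring
\[
\kappa\otimes_eX\simeq\kappa\otimes_{e\otimes e}e\simeq\kappa\otimes_{\kappa\otimes\kappa}(\kappa\otimes_e\kappa)
\]
and its map to $\THH(\kappa)$ do not depend on $r$ and $j$.
By \eqref{koszul}, this ring is a finite extension of shifts of $\THH(\kappa)$ as a module over itself.
So $\kappa\otimes_eP$ is an extension of the same shifts of the cofiber of $\sigma\epsilon$ on $\THH(\kappa)\otimes U$.
By Lemma \ref{epsilon}, the homotopy of that cofiber is a finitely generated torsion $\kappa[\mu]$-module, and so it is bounded.
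Lemma \ref{nakayama} now bounds $U\otimes P$ uniformly.
The $X$-linear action of $p$ and $u$ on $X\otimes U$, and hence on $P$, is nilpotent of an order that depends only on $U$.
Thus $P$ is a retract of $P/(p^l,u^l)$ for a uniform $l$.
The latter is a finite extension of shifts of $\Lambda\otimes_eP$, which is uniformly bounded above by the proof of Lemma \ref{nakayama}.
We conclude that $U\in\mathcal{T}$.

By the thick subcategory theorem \cite{HS}, $\mathcal{T}$ consists of the finite spectra of type $\ge m$, for some finite $m$.
Suppose that $m>n+2$, and let $V$ have type $m-1$, with a $v_{m-1}$-self map $w$.
Since $\Kt(R)$ is $T(m-1)$-acyclic, some power $w^l$ is zero in $\pi_*(\Kt(R)\otimes\End(V))$, and hence in $\pi_*(\THH(R)\otimes\End(V))^{h\TT}$.
So $X\otimes V$ is an equivariant retract of $X\otimes V/w^l$, for all $r$ and $j$.
As $V/w^l\in\mathcal{T}$, we get $V\in\mathcal{T}$, a contradiction.
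\end{proof}

\section{Nilpotence of the Tower}\label{sec-bounds}

In this section we show that the $B$-module $B\otimes F$ is not nilpotent (Theorem \ref{lower}), while its $K(n+1)$-localization is (Theorem \ref{upper}).

\subsection{Lower Bound}

We first detect any single class $v^Ma_\lambda^N$ by choosing the twist close to the identity.

\begin{lem}\label{base}
For all $M$ and $N$, there are $r,k\ge1$ such that $v^Ma_\lambda^N$ does not vanish on the $C_{p^k}$-ring $X_k(e,g^r)$.
\end{lem}

\begin{proof}
\emph{Step 1: the untwisted case.}
Put $X=\THH(e)$, and suppose that the class vanishes on this $\TT$-ring.
Since $a_\lambda$ becomes invertible in the Tate construction, $X^{t\TT}$ is then $T(n+1)$-acyclic.
So is $X_{h\TT}$, because $X$ is an $e$-module.
Hence $X^{h\TT}$ and $\TC(e)$ are $T(n+1)$-acyclic.
By Theorem \ref{purity}(1) and (2) we get $\KK(E)=0$, which contradicts (3).

\emph{Step 2: finite approximations.}
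Let $e^\bullet=\kappa^{\otimes_e(\bullet+1)}$.
We claim that $X\to\Tot\THH(e^\bullet)$ is an equivalence modulo $p$.
Both sides are $\mm$-complete modulo $p$, the source by Lemma \ref{fg}, so we may check this modulo $(p,u_1,\dots,u_{n-1})$.
Now $\THH(e^\bullet)$ is the Amitsur complex of $X\to\THH(\kappa)$, whose fiber $I$ is connective.
We must therefore show that $\lim_mI^{\otimes_Xm}\otimes_XP=0$ for $P=X/(p,u_1,\dots,u_{n-1})$.
The homotopy groups of $P$ have finite length, so each $\tau_{\le t}P$ is a finite extension of $\THH(\kappa)$-modules, and its tower is pro-zero.
The tower of $\tau_{>t}P$ consists of $t$-connected spectra.
Letting $t$ grow proves the claim.

Put $Y_m=\Tot_m\THH(e^\bullet)$.
This spectrum has finite homotopy groups in each degree.
For a $p$-complete spectrum, the $\TT$-fixed points are the limit of the $C_{p^k}$-fixed points.
Writing $S(l\lambda)$ for the unit sphere of $l\lambda$, we get
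\[
(X\otimes F\otimes S^{N\lambda})^{h\TT}\simeq\lim_{k,l,m}\map(S(l\lambda)_+,Y_m\otimes F\otimes S^{N\lambda})^{hC_{p^k}}.
\]
Each $S(l\lambda)$ is a finite free $C_{p^k}$-complex, so the terms have finite homotopy groups and there is no $\lim^1$.
By Step 1, there are $k\geq1$ and $m$ such that $v^Ma_\lambda^N$ does not vanish on the $C_{p^k}$-ring $Y_m$.
Put $e'=\Tot_me^\bullet$.
As $\THH(e')$ maps to $Y_m$, the class does not vanish on $\THH(e')=X_k(e',1)$ either.

\emph{Step 3: untwisting.}
The map $e\to\kappa$ is $g$-equivariant, so $e\to e'$ is a map of $\ZZ$-rings.
The ring $e'$ is connective, since it is the cofiber of $\mathrm{fib}(e\to\kappa)^{\otimes_e(m+1)}\to e$.
It has finite total homotopy, since each term of $e^\bullet$ does.
It is thus almost of finite presentation over $\Sph$ \cite[Proposition 7.2.4.31]{HA}, and so it has only finitely many endomorphisms up to homotopy.
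Choose $r$ such that $g^r$ is homotopic to the identity as a ring automorphism of $e'$.
We obtain a map of $\ZZ$-rings $(e,g^r)\to(e',1)$, and hence a map of $C_{p^k}$-rings $X_k(e,g^r)\to X_k(e',1)$.
\end{proof}

Next, the Frobenius allows us to increase the power of $v$.
For $j\ge k$, let $\chi_k$ be the character of $C_{p^j}$ pulled back from the character $\lambda$ of the quotient $C_{p^k}$.

\begin{lem}\label{step}
For every $N$ there is an $M_0$ such that the following holds for all $r\ge1$, $j\ge k\ge1$ and $M\ge M_0$.
If $v^{M+1}a_{\chi_k}^N$ vanishes on $X_{j+1}(e,g^r)$, then $v^Ma_{\chi_k}^N$ vanishes on $X_j(e,g^r)$.
\end{lem}

\begin{proof}
Choose $b$ and $c$ for which Proposition \ref{segal} holds and Proposition \ref{canvan} holds for $V=F/v$.
Choose $M_0$ with $M_0|v|>b+2N$.
Abbreviate $\chi=\chi_k$ and $X_j=X_j(e,g^r)$.

By assumption, the class $v^Ma_\chi^N$ of $X_{j+1}$ is the boundary of some
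\[
z\in\pi_{(M+1)|v|+1}(X_{j+1}\otimes F/v\otimes S^{N\chi})^{hC_{p^{j+1}}}.
\]
By Proposition \ref{canvan}, multiplication by $a_\lambda^c$ on this spectrum factors through a $(b+2N)$-truncated spectrum.
Hence $a_\lambda^cz=0$.
Since $S(c\lambda)$ is a finite free $C_p$-complex, $a_\lambda^c$ induces an equivalence on $C_p$-Tate constructions.
The character $\chi$ is trivial on $C_p\le C_{p^{j+1}}$, and we conclude that $z$ maps to zero in
\[
(X_{j+1}^{tC_p}\otimes F/v\otimes S^{N\chi})^{hC_{p^j}}.
\]
Taking boundaries, $v^Ma_\chi^N$ vanishes on the $C_{p^j}$-ring $X_{j+1}^{tC_p}$.
By Proposition \ref{segal}, the map
\[
\varphi\colon(X_j\otimes F\otimes S^{N\chi})^{hC_{p^j}}\to(X_{j+1}^{tC_p}\otimes F\otimes S^{N\chi})^{hC_{p^j}}
\]
has $(b+2N)$-truncated fiber, so it is injective on $\pi_{M|v|}$.
As $\varphi$ is unital, the claim follows.
\end{proof}

\begin{thm}\label{lower}
For every $N$ there are $r,k\ge1$ such that, for all $M$, the class $v^Ma_\lambda^N$ does not vanish on the $C_{p^k}$-ring $\Kt(R_{rp^k})$.
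In particular, the $B$-module $B\otimes F$ is not nilpotent.
\end{thm}

\begin{proof}
Take $M_0$ from Lemma \ref{step}, and then take $r$ and $k$ from Lemma \ref{base} for the pair $(M_0,N)$.
This order of choices is possible because $M_0$ does not depend on $r$ and $k$.
By induction on $i\ge0$, the class $v^{M_0+i}a_{\chi_k}^N$ does not vanish on $X_{k+i}(e,g^r)$.
Equivalently, $v^{M_0+i}a_\lambda^N$ does not vanish on the $C_{p^k}$-ring $X_{k+i}(e,g^r)^{hC_{p^i}}$.
By Lemma \ref{k-to-x}, this ring receives an equivariant ring map from $\Kt(R_{rp^k})$, which proves the first claim.
The second follows from Proposition \ref{split-euler}.
\end{proof}

\subsection{Upper Bound}

Let $E'$ be the Lubin--Tate spectrum of the Honda formal group of height $n+1$ over $\Fp$, with the trivial $\TT$-action.
We write $\pi_0E'=\ZZ_p[[w_1,\dots,w_n]]$ and $\pi_0E'^{B\TT}=\pi_0E'[[x]]$ for the standard coordinates.
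Modulo $(p,w_1,\dots,w_{n-1})$, the $p$-series has the form
\begin{equation}\label{pseries}
[p](x)=x^{p^n}f,\qquad f=(\text{unit})\cdot w_n+x^\ell,\qquad\ell=p^{n+1}-p^n\ge2.
\end{equation}

\begin{lem}\label{ringY}
There is a map of $\TT$-rings $E'\to Y$ such that:
\begin{enumerate}
\item It has a retraction in $\Sp^{B\TT}$.
\item There is a ring map $E\to L_{K(n)}Y^{tC_p}$.
\end{enumerate}
\end{lem}

\begin{proof}
We use \cite[Theorem 2.38]{Null}.
It provides a fully faithful functor $\OO\mapsto E'(\OO)$ from perfect $\Fp$-algebras to $K(n+1)$-local $E'$-algebras, with $\pi_0E'(\OO)=W(\OO)[[w_1,\dots,w_n]]$.
Its image consists of the algebras whose reduction modulo $(p,w_1,\dots,w_n)$ is even and has perfect $\pi_0$.

The degree $p$ self-map of $\TT$ induces an endomorphism of $E'^{B\TT}$, which reduces to a power of the Frobenius on $\Fp[[x]]$.
The $K(n+1)$-localized colimit along this endomorphism is therefore $E'(\Fp[[x]]_{\mathrm{perf}})$.
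Let $L$ be a completed algebraic closure of $\Fp((\varpi))$, and let $\OO$ be its valuation ring.
We obtain a map of $E'$-algebras $E'^{B\TT}\to E'(\OO)$ which reduces to $x\mapsto\varpi$.
Define
\[
Y=E'(\OO)\otimes_{E'^{B\TT}}E'.
\]
This pushout is formed in $\TT$-rings, using the counit $E'^{B\TT}\to E'$ and the trivial actions on $E'^{B\TT}$ and $E'(\OO)$.

For (1), the sequence $(p,w_1,\dots,w_n,x)$ generates the maximal ideal of $\pi_0E'^{B\TT}$.
It is regular on $\pi_0E'(\OO)$, with quotient $\OO/\varpi$.
Lift an $\Fp$-basis of $\OO/\varpi$ which contains $1$.
This exhibits the completion of $E'(\OO)$ at the maximal ideal as a completed free $E'^{B\TT}$-module, with the unit as a basis element.
Hence $E'^{B\TT}\to E'(\OO)$ has a module retraction, and its base change is the required retraction.

For (2), the ring $L_{K(n)}Y^{tC_p}$ receives a ring map from
\[
C=L_{K(n)}(E'(\OO)\otimes_{E'^{B\TT}}E'^{tC_p})\simeq L_{K(n)}(E'(\OO)[x^{-1}]/[p](x)).
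\]
By \eqref{pseries}, the image of $f$ in $\OO[[w_n]]$ has constant term $\varpi^\ell$, and its linear coefficient is a unit.
By Weierstrass division, $\OO[[w_n]]/f\cong\OO$.
Under this isomorphism $w_n$ becomes a unit multiple of $\varpi^\ell$, and so $x$ becomes a unit multiple of $\varpi$.
It follows that $C/(p,w_1,\dots,w_{n-1})$ is even with $\pi_0=L$.
By completeness, $C$ is even periodic and $\pi_0C/(p,w_1,\dots,w_{n-1})=L$.
The formal group over the algebraically closed field $L$ has height $n$, so it is a base change of the Honda formal group over $\kappa$.
The universal property of Lubin--Tate spectra \cite[Theorem 5.0.2]{Ell2} now gives a ring map $E\to C$.
\end{proof}

\begin{thm}\label{upper}
The $B$-module $(L_{K(n+1)}B)\otimes F$ is nilpotent.
\end{thm}

\begin{proof}
Put $X=\THH(\tau_{\ge0}A)$, so that $B\simeq L_{T(n+1)}\TC(X)$ by Theorem \ref{purity}.
For a connective spectrum $P$ with a $\TT$-action, define
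\[
D(P)=L_{T(n+1)}\big((X\otimes P)^{tC_p}\big)^{h\TT}.
\]
This is a functor to modules over $(X^{tC_p})^{h\TT}$.
We regard it as a functor to $B$-modules by means of $\TC(X)\to X^{h\TT}$ and the Frobenius of $X$.
Let $s=\tau_{\ge0}E'$ and $y=\tau_{\ge0}Y$, with $Y$ as in Lemma \ref{ringY}.

We first show that $D(y)$ is split.
Let $Z=(X\otimes y)^{tC_p}$.
The Frobenius gives a map of $\TT$-rings $X\to Z$, which is adjoint to a ring map $\tau_{\ge0}A\to Z$.
By the naturality of the trace, the structure map of $D(y)$ factors through \eqref{trace} as
\[
B\to\KK(Z)\to L_{T(n+1)}Z^{h\TT}=D(y).
\]
As an algebra over $\tau_{\ge0}A$, the ring $Z$ is $T(n+1)$-acyclic, so $\KK(Z)\simeq\KK(L_{T(n)}Z)$.
The ring $L_{T(n)}Z$ is an $A$-algebra, hence $K(n)$-local.
It is also an algebra over $L_{T(n)}y^{tC_p}\simeq L_{K(n)}Y^{tC_p}$, and hence over $E$.
By Lemma \ref{galois}(3), it receives an $A$-algebra map from every $A_{p^i}$.
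Thus $B\to D(y)$ factors through every $B_{p^i}$, as claimed.
By Lemma \ref{ringY}(1), the module $D(s)$ is a retract of $D(y)$, so it is nilpotent.

Next, give $s$ the trivial cyclotomic structure.
The functor $\TC/p$ preserves colimits of connective cyclotomic spectra \cite[\S2]{CMM}, so $\TC(X)\otimes s\to\TC(X\otimes s)$ is a $p$-adic equivalence.
By \cite[\S II.4]{NS}, the target is $p$-adically the equalizer of the ring maps
\[
\mathrm{can},\varphi\colon(X\otimes s)^{h\TT}\to\big((X\otimes s)^{tC_p}\big)^{h\TT},
\]
and the fiber of $\mathrm{can}$ is $p$-adically $\Sigma(X\otimes s)_{h\TT}$.
This fiber is $T(n+1)$-acyclic because $X$ is.
Both maps are maps of algebras over their equalizer.
Hence the $B$-module $L_{T(n+1)}(B\otimes s)\simeq L_{T(n+1)}(B\otimes E')$ is the fiber of an endomorphism of $D(s)$, and so it is nilpotent.

Finally, by the theorem of Hopkins--Ravenel \cite[Chapter 8]{Orange}, the spectrum $L_{n+1}\Sph$ lies in the thick subcategory generated by the spectra $E'\otimes W$, with $W$ arbitrary.
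Split modules, and hence nilpotent modules, are closed under $T(n+1)$-localized tensor product with any spectrum.
It follows that $B\otimes F\otimes L_{n+1}\Sph\simeq(L_{K(n+1)}B)\otimes F$ is nilpotent.
\end{proof}

\section{Cyclotomic Completion}\label{sec-main}

We now compare the two bounds.
We shall use that a $T(h)$-local module over a $K(h)$-local ring is $K(h)$-local.
Indeed, such a module is $L_h$-local because $L_h$ is smashing \cite{Orange}, and the $T(h)$- and $K(h)$-localizations agree on $L_h$-local spectra.

\begin{thm}\label{subgroups}
Let $H\le\GG_n$ be an infinite closed subgroup, and let $E^{hH}$ be the fixed point spectrum of \cite{DH}.
Then $\KK(E^{hH})$ is not $K(n+1)$-local.
\end{thm}

\begin{proof}
The group $\GG_n$ has an open torsion-free subgroup consisting of strict automorphisms.
Hence $H$ contains a strict automorphism $g$ of infinite order.
By Theorems \ref{lower} and \ref{upper}, the associated ring $B=\KK(E^{h\ZZ})$ is not $K(n+1)$-local.
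The ring map $E^{hH}\to E^{h\ZZ}$ makes $B$ a module over $\KK(E^{hH})$, which is therefore not $K(n+1)$-local either.
\end{proof}

\begin{thm}\label{main}
For $h\ge3$, the cyclotomically complete spectrum $\Sph_{T(h)}\om{h}$ is not $K(h)$-local.
\end{thm}

\begin{proof}
Put $n=h-1\ge2$ and $H=\ker(\det\colon\GG_n\to\ZZ_p^\times)$.
This is a closed subgroup of dimension $n^2-1>0$.
We have $\Sph_{K(n)}\om{n}\simeq E^{hH}$ by \cite[\S5]{Cyclo}, as recalled in \cite[Example 1.6]{BMCSY}.
By Theorem \ref{semiadd}(3),
\begin{equation}\label{module}
\KK(E^{hH})\simeq\KK(\Sph_{K(n)})\om{h}
\end{equation}
is a $T(h)$-local module over $\Sph_{T(h)}\om{h}$.
By Theorem \ref{subgroups} this module is not $K(h)$-local, so neither is the ring.
\end{proof}

\begin{thm}\label{coassembly}
Let $\ZZ$ act on $E$ through a strict automorphism $g$ of infinite order.
Then $\KK(E^{h\ZZ})\to\KK(E)^{h\ZZ}$ is not an equivalence.
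If $\det(g)=1$, then both sides are cyclotomically complete.
\end{thm}

\begin{proof}
The $B$-module $\KK(E)$ is split, and $\KK(E)^{h\ZZ}$ is the fiber of its $B$-linear endomorphism $g-1$.
Hence $\KK(E)^{h\ZZ}\otimes F$ is nilpotent, whereas $B\otimes F$ is not, by Theorem \ref{lower}.

If $\det(g)=1$, then each side is a module over the ring $\KK(E^{h\ker(\det)})$, and so a retract of its tensor product with this ring.
By \eqref{module}, that tensor product is a module over $\Sph_{T(n+1)}\om{n+1}$, and is therefore cyclotomically complete.
\end{proof}

\end{document}
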